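\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\LL}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dive}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The sharp integrability condition for uniqueness of stochastic continuity equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stochastic continuity equation in $\R^d$, $d\ge2$, with drift in $L^q_tL^p_x$, $p,q<\infty$. We find the necessary and sufficient condition on $(p,q,r)$ for uniqueness in $L^\infty_tL^r_x$, equality cases included. It is the Ladyzhenskaya-Prodi-Serrin condition for $r=1$, it is strictly weaker for every $r>1$, and it reduces to $p,q\ge2$ for bounded solutions. Nothing is assumed on the divergence of the drift or on the sign of the solution. For an arbitrary Borel drift, we also prove uniqueness of signed measure solutions with finite kinetic energy.
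\end{abstract}

\section{Introduction}

This paper determines the Lebesgue exponents for which the stochastic continuity equation has at most one solution. The Cauchy problem is
\begin{equation}\label{SCE}
\left\{
\begin{aligned}
&\partial_t u+\dive\Big(u\,\big(b(t,x)+\frac{dB_t}{dt}\big)\Big)=0,\\
&u|_{t=0}=u_0,
\end{aligned}
\right.
\end{equation}
posed in $U_T=[0,T]\times\R^d$, $d\ge2$, in the Stratonovich sense. The drift $b$ is a deterministic Borel vector field, and $B$ is a $d$-dimensional Brownian motion on a stochastic basis $(\Omega,\mathcal F,(\mathcal F_t),\PP)$ with the usual conditions. The filtration may be larger than that of $B$.

\medskip
Without noise, the uniqueness theory of DiPerna, Lions \cite{DL} and Ambrosio \cite{Am} requires one derivative of $b$. Flandoli, Gubinelli, Priola \cite{FGP} found that the noise allows H\"older drifts. Building on \cite{KR,FF}, Neves and Olivera \cite[Theorem 2.1]{NO} proved uniqueness of bounded weak solutions when $\dive b=0$ and
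\begin{equation}\label{LPS}
b\in L^q(0,T;L^p(\R^d)),\qquad p,q<\infty,\qquad \frac dp+\frac2q<1 .
\end{equation}
They asked whether this Ladyzhenskaya-Prodi-Serrin condition is sharp.

\medskip
Our main result is the following. Let $1\le p,q<\infty$ and $1\le r\le\infty$. \emph{Weak solutions in $L^\infty(0,T;L^r(\R^d))$ are unique for every $b\in L^q(0,T;L^p(\R^d))$ if, and only if,}
\begin{equation}\label{C}
q\ge2\qquad\text{and}\qquad
\Big[\ \ \frac2p+\frac1r\le1\quad\text{or}\quad
\frac dp+\frac2q\le1+\frac dq\Big(1-\frac1r\Big)\ \Big].
\end{equation}
Sufficiency is Theorem \ref{uni} and necessity is Theorem \ref{nonuni}. For $r=1$, condition \eqref{C} is $d/p+2/q\le1$, and uniqueness then holds even among signed measures. For the bounded solutions of \cite{NO} it is just $p,q\ge2$, in every dimension. Whenever $1/p+1/r\le1$, the uniqueness is path-by-path. The method also shows that, for any Borel drift, there is at most one signed measure solution with $\iint|b|^2\,d|u_t|\,dt<\infty$, see Theorem \ref{energy}.

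\bigskip
The closest positive result is due to Beck, Flandoli, Gubinelli, Maurelli \cite{BFGM}. They proved path-by-path uniqueness in Lebesgue classes for $d/p+2/q\le1$, with no condition on the divergence, and suggested that no general result holds beyond this range. The form-bounded drifts of \cite{KSS,LZ} are still critical under parabolic scaling. For $L^2_{\rm loc}$ drifts with controlled divergence, Fedrizzi, Neves, Olivera \cite{FNO} obtained uniqueness in a restricted class of solutions adapted to the Brownian filtration, see also Maurelli \cite{Ma}.

On the negative side, Modena and Schenke \cite{MS} constructed divergence-free drifts in $C_tL^p_x$ on the torus with non-unique $L^r$ solutions, defined up to a stopping time, when $1<p<d$ and $1/p+1/r>1$. They left the rest of the range $p<d$ open. Moerschell and Sorella \cite{MoSo} showed that bounded solutions of the advection-diffusion equation need not be unique when $p<2$ or $q<2$. For counterexamples at the level of the SDE, see \cite{LR,LZ}.

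\bigskip
As in \cite{NO,BFGM}, we test the solution against a function transported by a smooth drift. From \cite{BFGM} we also take the idea of estimating the moments of its gradient through a parabolic system. The new ingredient is the choice of the dual equation. We add a damping term, and we choose both the drift and the damping according to the current size of those moments. Where the gradient is small, the singular part of $b$ is discarded at small cost. Where it is large, that part is kept, and the damping compensates the stretching it produces.

The counterexample is a self-similar cascade in the tradition of Aizenman \cite{Ai} and Depauw \cite{De}. Moving cubes at different times is an idea of Bru\`e, Colombo, Kumar \cite{BCK}, and running a cascade so fast that the noise is a perturbation is used in \cite{MoSo}.

\bigskip
The paper is organized as follows. We end this section with the notion of solution. Section 2 proves uniqueness, Section 3 proves non-uniqueness, and Section 4 discusses existence, stability and what remains open.

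\subsection{Weak solutions}

We write $L^qL^p$ for $L^q(0,T;L^p(\R^d))$, $\|\cdot\|_p$ for the norm of $L^p(\R^d)$, and $r'$ for the exponent conjugate to $r$. Functions are identified with measures, and $\la u,\vp\ra=\int\vp\,du$. A family $(u_t)_{t\in[0,T]}$ of signed Radon measures is \emph{admissible} if $t\mapsto\la u_t,\vp\ra$ is continuous for each $\vp\in C_c^\infty(\R^d)$, and
\begin{equation}\label{adm}
\sup_{t\le T}\int e^{-|x|}\,d|u_t|+\int_0^T\!\!\int e^{-|x|}\,|b|\,d|u_t|\,dt<\infty .
\end{equation}

\begin{definition}
A weak solution of \eqref{SCE} is an adapted, almost surely admissible process $u$ such that, for each $\vp\in C_c^\infty(\R^d)$, almost surely for all $t$,
\begin{equation}\label{ito}
\la u_t,\vp\ra=\la u_0,\vp\ra+\int_0^t\la u_s,b\cdot\nabla\vp+\tfrac12\Delta\vp\ra\,ds
+\int_0^t\la u_s,\nabla\vp\ra\cdot dB_s .
\end{equation}
It is a weak $L^r$-solution if $\sup_t\|u_t\|_r<\infty$ almost surely.
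\end{definition}

Equation \eqref{ito} is the It\^o form of \eqref{SCE}, so the solutions of \cite{NO} have modifications which are weak $L^\infty$-solutions in this sense. If $b\in L^qL^p$ and $1/p+1/r\le1$, then \eqref{adm} is automatic for $L^r$-solutions.

\begin{lemma}\label{shift}
An adapted, almost surely admissible process is a weak solution if and only if, almost surely, for all $t$ and all $\vp\in C_c^\infty(\R^d)$,
\begin{equation}\label{path}
\la u_t,\vp(\cdot-B_t)\ra=\la u_0,\vp\ra+\int_0^t\la u_s,b(s,\cdot)\cdot\nabla\vp(\cdot-B_s)\ra\,ds .
\end{equation}
\end{lemma}

\begin{proof}
This is the usual change of frame, see \cite{NO,BFGM}. Let $\phi_\delta$ be a mollifier. Given \eqref{ito}, apply It\^o's product rule to $(u_t*\phi_\delta)(x)\,\vp(x-B_t)$ and integrate in $x$. The martingale terms add up to the gradient of the product, and the second order terms to half its Laplacian, so both disappear. Let $\delta\to0$ and use a countable dense set of test functions. For the converse, set $v_t=u_t(\cdot+B_t)$, apply the product rule to $(v_t*\phi_\delta)(x)\,\vp(x+B_t)$, integrate in $x$, and let $\delta\to0$.
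\end{proof}

Note that \eqref{path} makes sense for each fixed path of $B$.

\section{Uniqueness}

This section proves the following two theorems.

\begin{theorem}\label{uni}
Let $1\le p,q<\infty$ and $1\le r\le\infty$ satisfy \eqref{C}, and let $b\in L^qL^p$.

{\rm(i)} Two weak $L^r$-solutions of \eqref{SCE} with the same initial datum are indistinguishable. For $r=1$, the same holds for measure solutions with $\sup_t|u_t|(\R^d)<\infty$ almost surely.

{\rm(ii)} If $1/p+1/r\le1$, there is an event $\Omega_0$ of probability one such that, for every $\omega\in\Omega_0$ and every $u_0$, equation \eqref{path} has at most one admissible solution with $\sup_t\|u_t\|_r<\infty$.
\end{theorem}

\begin{theorem}\label{energy}
Let $b$ be any Borel vector field. Two weak solutions of \eqref{SCE} with the same initial datum, both satisfying
$\int_0^T\!\int|b|^2\,d|u_t|\,dt<\infty$ almost surely, are indistinguishable.
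\end{theorem}

By linearity we take $u_0=0$. Fix $\vp\in C_c^\infty(\R^d)$ with $|\vp|\le1$. It suffices to show that $\la u_T,\vp\ra=0$, since we may then replace $T$ by any smaller rational time and let $\vp$ run through a countable set.

\subsection{The damped dual equation}

Call a function or vector field on $U_T$ \emph{simple} if, on each interval of a finite partition of $[0,T]$, it is independent of time and belongs to $C_c^\infty(\R^d)$. Given simple $a$ and $V\ge0$, let $X_{t,s}(x)$, $s\ge t$, be the flow of $dX=a(s,X)\,ds+dB_s$, and put
$$
\Psi(t,x)=\vp(X_{t,T}(x))\,\exp\Big(-\int_t^TV(s,X_{t,s}(x))\,ds\Big).
$$
Then $|\Psi|\le1$, and $\Psi(t,\cdot)$ is independent of $\mathcal F_t$. For each path, $\psi(t,x)=\Psi(t,x+B_t)$ has compact support, is $C^1$ on each interval of the partition, and solves
$$
\partial_t\psi+a(t,x+B_t)\cdot\nabla\psi=V(t,x+B_t)\,\psi .
$$
Equation \eqref{path} is the ordinary continuity equation for $u_t(\cdot+B_t)$. Testing it with $\psi$ gives
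\begin{equation}\label{dual}
\la u_T,\vp\ra=\int_0^T\la u_t,\mathcal E_t\ra\,dt,\qquad
\mathcal E=(b-a)\cdot\nabla\Psi+V\Psi .
\end{equation}
We will choose $a$ and $V$ so that $\mathcal E$ is small.

\medskip
Fix an even integer $n\ge2$ and define the deterministic quantities
$$
Q=\big(\E|\nabla\Psi|^n\big)^{1/n},\qquad
Z^j=\E\big[\Psi^{n-j}(\nabla\Psi)^{\otimes j}\big],\quad 0\le j\le n .
$$
Thus $|Z^j|\le Q^j$. The vector $Z=(Z^0,\dots,Z^n)$ is continuous, and smooth on each interval of the partition. It decays like a Gaussian in $x$, with all its spatial derivatives, because $\vp$ has compact support and the derivatives of $\Psi$ have deterministic bounds. This justifies the integrations by parts below.

Differentiating the definition of $\Psi$, we find
$$
\binom{\Psi}{\nabla\Psi}=J_{t,T}\binom{\vp}{\nabla\vp}(X_{t,T}),\qquad
\partial_sJ_{t,s}=J_{t,s}\begin{pmatrix}-V&0\\-\nabla V&\nabla a-V\,{\rm Id}\end{pmatrix}(s,X_{t,s}),
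$$
with $J_{t,t}={\rm Id}$ and $(\nabla a)_{ik}=\partial_ia^k$. Let $\LL=-\partial_t-\frac12\Delta$. The Feynman-Kac formula for the $n$-th tensor power gives
$$
\LL Z^j+nVZ^j=a\cdot\nabla Z^j+\nabla a\star Z^j+\nabla V\star Z^{j-1},
$$
where $Z^{-1}=0$ and $\star$ denotes bilinear maps depending only on $d,n,j$. Moving the derivatives off $a$ and $V$, we obtain
\begin{equation}\label{sys}
\begin{gathered}
\LL Z^j+nVZ^j=\dive F^j+G^j,\\
|F^j|\le C\big(|a||Z^j|+V|Z^{j-1}|\big),\quad
|G^j|\le C\big(|a||\nabla Z^j|+V|\nabla Z^{j-1}|\big).
\end{gathered}
\end{equation}
We now reduce this system to a scalar inequality. Let $\varpi(x)=\exp\sqrt{1+|x|^2}$.

\begin{lemma}\label{scalar}
There is a $C^2$ function $\Phi\ge0$, depending only on $d,n$, such that $R=\Phi(Z)^{1/(4n)}$ satisfies $Q\le R\le CQ$ and has the following property. If $V\le R^2$, then $H=(\varpi R)^{4n}$ satisfies
\begin{equation}\label{sub}
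\LL H\le\dive\Xi+(C\alpha^2-V)H,\qquad|\Xi|\le C\alpha H,
\end{equation}
where $\alpha=1+|a|+V/R$ (with $0/0=0$), $\Xi$ is $C^1$ in $x$, and $C=C(d,n)$.
\end{lemma}

\begin{proof}
1. Let $\ell(z)$ be the linear form which contracts the indices of $z^n$ in pairs, so that $\ell(Z)=Q^n$. For $A\ge1$ put
$$
\Phi(z)=A\,\ell(z)^4+\sum_{j=0}^n|\ell(z)|^{4-2j/n}\,|z^j|^2 .
$$
This function is $C^2$, and $Q^{4n}\le\Phi(Z)\le CQ^{4n}$. Euler's identity for each term gives $D\Phi(z)\cdot z\ge\Phi(z)$. On the compact set $\{\ell(z)=1,\ \max_j|z^j|\le1\}$ we have
$$
D^2\Phi(\zeta,\zeta)\ge(12A-C)\,\ell(\zeta)^2-C|\ell(\zeta)||\zeta|+2|\zeta|^2,
$$
with $C$ independent of $A$. Fix $A$ so large that the right side is at least $|\zeta|^2$. The function $\Phi$ is homogeneous of degree $4n$ under the dilations $z^j\mapsto s^jz^j$. Hence, at $z=Z(t,x)$ and with $D_j=\partial/\partial z^j$,
$$
|D_j\Phi|\le CQ^{4n-j},\quad|D_iD_j\Phi|\le CQ^{4n-i-j},\quad
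D^2\Phi(\zeta,\zeta)\ge\sum_jQ^{4n-2j}|\zeta^j|^2 .
$$
These bounds also hold where $Q=0$, because $D\Phi$ and $D^2\Phi$ vanish there.

\medskip
2. Let $\mathcal D^2=\sum_jQ^{4n-2j}|\nabla Z^j|^2$. Where $Q>0$, step 1 and \eqref{sys} give
$$
|F^j|\le C\alpha Q^j,\qquad|G^j|\le C\alpha Q^{j-2n}\mathcal D,\qquad
|\nabla(D_j\Phi(Z))|\le CQ^{2n-j}\mathcal D .
$$
Set $H_0=\Phi(Z)$ and $\Xi_0=\sum_jD_j\Phi(Z)\cdot F^j$, so that $|\Xi_0|\le C\alpha H_0$. By the chain rule,
$$
\LL H_0\le\dive\Xi_0-VH_0-\tfrac12\mathcal D^2
+\sum_j\big(D_j\Phi(Z)\cdot G^j-\nabla(D_j\Phi(Z))\cdot F^j\big).
$$
The last sum vanishes where $Q=0$, and elsewhere it is at most $C\alpha Q^{2n}\mathcal D$. Young's inequality gives \eqref{sub} for $H_0$. Finally, $w=\varpi^{4n}$ satisfies $|\nabla w|+|\Delta w|\le Cw$, and
$$
\LL(wH_0)=w\,\LL H_0-\dive(H_0\nabla w)+\tfrac12H_0\Delta w .
$$
Since $\alpha\ge1$, \eqref{sub} follows with $\Xi=w\Xi_0-H_0\nabla w$.
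\end{proof}

Fix $p_0\in(d,\infty)$ and an integer $m\ge p_0$ such that
$$
\gamma:=\frac12+\frac d2\Big(\frac1{p_0}+\frac1m\Big)<1 .
$$
Let $\X=L^{p_0}(\R^d)+L^\infty(\R^d)$ and $\kappa=2nm$. Multiply \eqref{sub} by $mH^{m-1}$, integrate by parts and use Young's inequality. For $f=H^{m/2}=(\varpi R)^\kappa$ we get
\begin{equation}\label{en}
-\frac d{dt}\int f^2+\frac12\int|\nabla f|^2\le\int(C_1\alpha^2-V)f^2,
\end{equation}
with $C_1=C_1(d,n,m)\ge1$. We set
$$
K=12C_1,\qquad\ve=1/(8C_1).
$$

\subsection{Choice of the drift and of the damping}

In the next definition, $W$ represents the error we accept in \eqref{dual}.

\begin{definition}
A function $0\le W\in C_c(\R^d)$ \emph{controls} a vector field $h\in C_c^\infty(\R^d)$ if, for every continuous $\rho\ge0$ with $f=(\varpi\rho)^\kappa\in H^1(\R^d)$,
\begin{equation}\label{ctrl}
\int_{\{|h|\rho>W\}}|h|^2f^2\le\ve\int\big(|\nabla f|^2+f^2\big)+2\int\min(W,\rho^2)\,f^2 .
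\end{equation}
\end{definition}

\begin{lemma}\label{budget}
{\rm(a)} The function $|h|^2$ controls $h$.

{\rm(b)} If $d<p<2r'$, then $h$ is controlled by some $W$ with
$$
\|W\|_{r'}\le C\|h\|_p^{q_*},\qquad q_*=\frac{2-d/r'}{1-d/p},
$$
where $C$ does not depend on $h$.
\end{lemma}

\begin{proof}
1. At a point where $|h|\rho>W\ge|h|^2$, we have $|h|^2\le\min(W,\rho^2)$. This proves (a).

\medskip
2. For (b), assume $h\ne0$. Fix $d<p_1<(p+d)/2$ and let $\lambda=L\|h\|_p^{p/(p-d)}$, with $L\ge1$ to be chosen. For $i\ge0$ put
$$
A_i=\{2^i\lambda<|h|\le2^{i+1}\lambda\},\qquad\ell_i=2^i/\lambda .
$$
Tile $\R^d$ by cubes $I$ of side $\ell_i$, and let $m_I^{p_1}=|I|^{-1}\int_{I\cap A_i}|h|^{p_1}$. Then
$$
\sum_I(\ell_im_I)^{p_1}\le\ell_i^{p_1-d}(2^i\lambda)^{p_1-p}\|h\|_p^p
=2^{-i(p+d-2p_1)}L^{d-p}=:\ve_i^{p_1}.
$$
Note that $\sum_i\ve_i^2\to0$ as $L\to\infty$. Since $p_1>d$, the H\"older and Sobolev inequalities on $I$ give
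\begin{equation}\label{sob}
4\int_{I\cap A_i}|h|^2g^2\le C_0\,m_I^2\int_I\big(\ell_i^2|\nabla g|^2+g^2\big),\qquad g\in H^1(\R^d).
\end{equation}
Choose continuous $\chi_I$ with $\one_I\le\chi_I\le\one_{3I}$, and define
$$
W_i=C_0\sum_Im_I^2\chi_I,\qquad W=\min(|h|^2,\lambda^2)+\sum_iW_i .
$$
All these sums are finite. We have $W_i\le C\ve_i^2\ell_i^{-2}$. Since $2r'>p_1>d$, also
$$
\|W_i\|_{r'}\le C\ve_i^2\,\ell_i^{d/r'-2}\le C\ve_i^2\,\lambda^{2-d/r'} .
$$
The first term of $W$ has $L^{r'}$ norm at most $\lambda^{2-p/r'}\|h\|_p^{p/r'}\le\lambda^{2-d/r'}$. This proves the bound on $\|W\|_{r'}$.

\medskip
3. We verify \eqref{ctrl}. By step 1, the set $\{|h|\le\lambda\}$ contributes at most $\int\min(W,\rho^2)f^2$. On $A_i$ we have $W\ge\lambda^2$, so $|h|\rho>W$ implies $\rho>1/(2\ell_i)$. At such points $f\le2g_i$, where
$$
g_i=\big(f-(\varpi/(4\ell_i))^\kappa\big)_+ .
$$
Everywhere, $g_i\le f\,\one_{\{\rho>1/(4\ell_i)\}}$, and $|\nabla g_i|\le|\nabla f|+\kappa f$ almost everywhere. By \eqref{sob}, the sets $A_i$ together contribute at most
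$$
C_0\sum_i\ve_i^2\int(|\nabla f|+\kappa f)^2+\int\sum_iW_i\one_{\{\rho>1/(4\ell_i)\}}\,f^2 .
$$
The last sum is bounded both by $W$ and by $C\rho^2\sum_i\ve_i^2$. Thus \eqref{ctrl} holds for a large $L$ independent of $h$.
\end{proof}

The following proposition is the core of the proof.

\begin{proposition}\label{key}
Let $c,h$ be simple vector fields. Let $W$ be piecewise constant in time, with $W(t)$ controlling $h(t)$, and let $\delta>0$. Then there are simple $a$ and $V\ge0$ such that, on $U_T$,
\begin{equation}\label{err}
|c+h-a|\,Q+V\le2KW+\delta e^{-|x|},\qquad Q(t,x)\le\Theta(t)\,e^{-|x|},
\end{equation}
where
\begin{equation}\label{Theta}
\Theta(t)^{4n}=C_*\Big(1+\int_t^T\frac{\|c_*(s)\|_\X^2}{(s-t)^\gamma}\,ds\Big),\qquad
c_*=|c|+|h|\one_{\{|h|^2>W\}} .
\end{equation}
The constant $C_*$ depends only on $d,n,m,p_0,T,\vp$ and an upper bound for $\|c\|_{L^2L^\infty}$.
\end{proposition}

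\begin{proof}
1. We first claim that $R$ has a bound and a modulus of continuity on $U_T$ which are common to all simple pairs with $|a|\le|c|+|h|$ and $0\le V\le KW$. In this step only, constants may depend on $c,h,W$.

We use the standard estimate for the heat equation, see \cite[Chapter 4]{Kr}: if $1<\sigma<\infty$, $\mu>0$, $(\LL+\mu)z=\dive F+G$ and $z(T)=0$, then, in the norm of $L^\sigma(U_T)$,
$$
\mu^{1/2}\|z\|+\|\nabla z\|\le C(d,\sigma)\big(\|F\|+\mu^{-1/2}\|G\|\big).
$$
Apply it with $\sigma>d+2$ to $z=e^{\mu(t-T)}(Z-Z(T))$. By \eqref{sys}, the right side is at most $C(1+\|z\|+\mu^{-1/2}\|\nabla z\|)$ for $\mu\ge1$. Taking $\mu$ large, we bound $Z$ and $\nabla Z$, hence $F^j$, $G^j$ and $VZ^j$, in $L^\sigma(U_T)$. The heat kernel and its gradient belong to $L^{\sigma'}(U_T)$. The claim follows from Duhamel's formula and the continuity of translations in $L^{\sigma'}$.

\medskip
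2. Put $\rho=R/K$ and $V_*=K\min(W,\rho^2)$. Choose $\delta'>0$ with $\delta'\le\delta e^{-|x|}$ on the support of $h$. We construct $V$ and $a=c+\theta h$, $0\le\theta\le1$, such that
\begin{equation}\label{feed}
\begin{gathered}
0\le V\le V_*\le V+1,\\
\theta>0\ \Rightarrow\ |h|R>KW,\qquad
\theta<1\ \Rightarrow\ |h|R\le KW+\delta' .
\end{gathered}
\end{equation}
Take a partition $(t_i)$ on whose intervals $c,h,W$ do not depend on time. For $t\in[t_{i-1},t_i]$, let $\bar R=R(t_i,\cdot)$ and $\bar V_*=\min(KW,\bar R^2/K)$. By step 1, the partition can be fixed in advance so that
$$
|V_*-\bar V_*|\le1/3,\qquad|h|\,|R-\bar R|\le\delta'/3 .
$$
The function $\bar R$ depends only on the coefficients after time $t_i$, so we may proceed backward from $T$. Between $t_{i-1}$ and $t_i$, let $V$ be a mollification of $(\bar V_*-\frac12)_+$ so fine that $(\bar V_*-\frac23)_+\le V\le(\bar V_*-\frac13)_+$. Let $\theta$ be smooth, equal to $0$ where $|h|\bar R\le KW+\delta'/3$, and equal to $1$ where $|h|\bar R\ge KW+2\delta'/3$. Then \eqref{feed} holds. Since $Q\le R$, it implies the first inequality in \eqref{err}.

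\medskip
3. We have $V\le R^2/K$, so Lemma \ref{scalar} applies, and
$$
\alpha^2\le4\big(1+|c|^2+\theta|h|^2+V/K\big).
$$
Inequality \eqref{ctrl} is unchanged if $f$ is multiplied by a constant. Together with \eqref{feed}, it gives for $f=(\varpi R)^\kappa$
$$
\int\theta|h|^2f^2\le\ve\int\big(|\nabla f|^2+f^2\big)+\frac2K\int(V+1)f^2 .
$$
Insert both bounds in \eqref{en}. As $4C_1\ve=\frac12$ and $12C_1/K=1$, the gradient terms and the terms containing $V$ cancel. We are left with
$$
-\frac d{dt}\int f^2\le C\big(1+\|c(t)\|_\infty^2\big)\int f^2 .
$$
By Gronwall's lemma, $\sup_t\|H(t)\|_m\le C_*$. In particular $\rho(t)$ is bounded in $L^{2\kappa}\subset\X$.

\medskip
4. Where $\theta>0$ and $|h|^2\le W$, we have $|h|<\rho$. Also $V/R\le\rho$. Therefore $\alpha\le1+c_*+2\rho$. If $P_t$ denotes the heat semigroup, \eqref{sub} gives
$$
H(t)\le P_{T-t}H(T)+\int_t^T\big(\dive P_{s-t}\Xi(s)+C\,P_{s-t}(\alpha^2H)(s)\big)\,ds .
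$$
We use $\|P_sg\|_\infty+s^{1/2}\|\nabla P_sg\|_\infty\le Cs^{-d/(2k)}\|g\|_k$ and H\"older's inequality, noting that $\frac d2(\frac2{p_0}+\frac1m)\le\gamma$. The integrand is at most
$$
C(s-t)^{-\gamma}\big(1+\|\alpha(s)\|_\X^2\big)\|H(s)\|_m .
$$
Since $(e^{|x|}Q)^{4n}\le H$, this proves the second inequality in \eqref{err}.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{uni}]
1. Let $n\ge r'$ be even if $r'\le p$, and let $n=2$ otherwise. Let $0<\eta<1$, and choose a simple $c_0$ with $\|b-c_0\|_{L^qL^p}<\eta$. Given a simple $g$ with $\|g\|_{L^qL^p}\le\eta$, we split $c_0+g=c+h$ as follows.

Suppose first that $p\ge2r'$, and take any $p_0>d$. Let $\beta=\|g(t)\|_p$, and let $0\le\chi\le1$ be smooth, equal to $1$ on the unit ball and supported in the ball of radius $2$. Put $c=c_0+\chi(g/\beta)g$ and $W=|h|^2$, with $c=c_0$ if $\beta=0$. Then $c_*\le|c_0|+2\beta$. Since $h$ vanishes where $|g|\le\beta$, we have $\|W(t)\|_{r'}\le\beta^2$.

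Suppose now that $p<2r'$. Then \eqref{C} gives $d/p+(2-d/r')/q\le1$. If $2r'\le d$, this and $q\ge2$ would force $p\ge2r'$. Hence $2r'>d$, and it follows that $p>d$ and $2<q_*\le q$. Put $c=c_0$, $h=g$, and take $W$ from Lemma \ref{budget}(b). Here $c_*\le|c_0|+|g|$. We choose $p_0\in(d,p)$ so close to $d$ that
$$
q_0:=\frac{1-p_0/r'}{1-p_0/p}\le\frac{3q}4 .
$$
This is possible, because for $p_0=d$ the quotient is at most $q_*/2$.

In both cases, $c$ is bounded in $L^2L^\infty$ and $c_*$ is bounded in $L^2(0,T;\X)$, uniformly in $g$. Apply Proposition \ref{key} with $\delta=\eta^2$, and integrate \eqref{Theta} in time. We obtain $a,V$ such that
\begin{equation}\label{master}
\begin{gathered}
|b-a|\,Q+V\le\Theta(t)\,e^{-|x|}\,|b-c_0-g|+W',\\
\|W'\|_{L^1L^{r'}}\le C\eta^2,\qquad\|\Theta\|_{L^4(0,T)}\le C(c_0).
\end{gathered}
\end{equation}
Here $W'=2KW+\eta^2e^{-|x|}$ is continuous in $x$. The constant $C$ is independent of $\eta,c_0,g$, and $C(c_0)$ is independent of $g$.

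\medskip
2. Let $r'\le p$. Since $n\ge r'$, we have $\|\mathcal E(t,x)\|_{L^{r'}(\Omega)}\le|b-a|Q+V$. By \eqref{master} and the inequalities of Jensen and H\"older,
$$
\E\|\mathcal E\|_{L^1L^{r'}}\le C(c_0)\,\|b-c_0-g\|_{L^qL^p}+C\eta^2 .
$$
The right side is made arbitrarily small by choosing first $\eta$ and then $g$. Thus there is a sequence of pairs $(a,V)$ along which $\|\mathcal E\|_{L^1L^{r'}}\to0$ almost surely. The exceptional set does not depend on $u$, and outside it \eqref{dual} gives $\la u_T,\vp\ra=0$. This proves (ii), and by Lemma \ref{shift} also (i) for $r'\le p$.

\medskip
3. Let $r'>p$, so that we are in the second case of step 1. For $r=1$, read $\|\cdot\|_r$ as the total variation and $\|\cdot\|_{r'}$ as the supremum. Fix $N>0$ and set
$$
\mathcal A_t=\sup_{s\le t}\|u_s\|_r+\int_0^t\!\!\int e^{-|x|}|b|\,d|u_s|\,ds,\qquad
\mu_t=\E\big[\one_{\{\mathcal A_t\le N\}}|u_t|\big].
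$$
Then $\|\mu_t\|_r\le N$ and $\iint e^{-|x|}|b|\,d\mu_t\,dt\le N$. The process $\mathcal A$ is adapted and nondecreasing, while $\Psi(t,\cdot)$ is independent of $\mathcal F_t$. Hence \eqref{dual} implies
\begin{equation}\label{loc}
\E\big[\one_{\{\mathcal A_T\le N\}}|\la u_T,\vp\ra|\big]\le\int_0^T\!\!\int\big(|b-a|\,Q+V\big)\,d\mu_t\,dt .
\end{equation}
Put $\tilde b=b-c_0$, $\beta(t)=\|\tilde b(t)\|_p$, $\lambda=\beta^{p/(p-p_0)}$, and
$$
b^l=\tilde b-\tilde b\,\one_{\{|\tilde b|\le\lambda,\ \lambda>l\}},\qquad l\ge1 .
$$
Since $\|\tilde b\,\one_{\{|\tilde b|>\lambda\}}\|_{p_0}\le1$ and $\lambda^{1-p/r'}\beta^{p/r'}=\beta^{q_0}$, we have
$$
\|b^l(t)\|_\X\le1+l,\qquad\|(\tilde b-b^l)(t)\|_{r'}\le\beta^{q_0}\one_{\{\lambda>l\}} .
$$

Fix a finite $k>2/(1-\gamma)$. We can approximate $b^l$ in $L^1(e^{-|x|}d\mu_t\,dt)$ by simple fields $g$ with $\|g\|_{L^qL^p}\le\eta$ and $\|g\|_{L^k(0,T;\X)}\le C(l)$. Indeed, truncating $b^l$ to a bounded field with compact support increases neither norm. By Lusin's theorem, the truncation is a limit of simple fields with a common bound and a common compact support, almost everywhere for $d\mu_t\,dt+dx\,dt$. Dominated convergence then applies in all three norms.

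For these $g$, formula \eqref{Theta} and H\"older's inequality give $\Theta\le C(c_0,l)$. By \eqref{master}, the right side of \eqref{loc} is at most
$$
CN\eta^2+N\,C(c_0)\,\big\|\beta^{q_0}\one_{\{\lambda>l\}}\big\|_{L^{4/3}(0,T)}
+C(c_0,l)\iint e^{-|x|}|b^l-g|\,d\mu_t\,dt .
$$
Recall that $0<q_0\le3q/4$. Let $g\to b^l$, then $l\to\infty$, then $\eta\to0$, and finally $N\to\infty$. We conclude that $\la u_T,\vp\ra=0$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
Take $n=2$ and $p_0=d+1$. Define $\mu_t$ as above, now with
$$
\mathcal A_t=\sup_{s\le t}\int e^{-|x|}\,d|u_s|+\int_0^t\!\!\int|b|^2\,d|u_s|\,ds .
$$
Let $d\mu=d\mu_t\,dt$. Then \eqref{loc} holds, and both $b$ and $e^{-|x|}$ belong to $L^2(\mu)$. Choose simple $c,h$ with $\|b-c\|_{L^2(\mu)}<\eta$ and $\|h\|_{L^2(\mu)}\le\eta$. Apply Proposition \ref{key} with $W=|h|^2$. Then $c_*=|c|$, so $\Theta$ is bounded independently of $h$. The right side of \eqref{loc} is at most
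$$
C(c,N)\,\|b-c-h\|_{L^2(\mu)}+2K\eta^2+\delta NT .
$$
Let $h\to b-c$ in $L^2(\mu)$, then $\delta,\eta\to0$, and then $N\to\infty$.
\end{proof}

\section{Non-uniqueness}

We now show that \eqref{C} is necessary. The counterexamples are global in time, and their drifts satisfy the one-sided divergence bound of the existence theory. The notation is independent of Section 2.

\begin{theorem}\label{nonuni}
Let $1\le p,q<\infty$ and $1\le r\le\infty$, and suppose that \eqref{C} fails. Then there is a compactly supported $b\in L^qL^p$, with $\dive b\ge-g(t)$ for some $0\le g\in L^1(0,T)$, and a weak solution $u$ of \eqref{SCE} with $u_0=0$, such that
$$
\sup_{t\le T}\|u_t\|_r\le C\quad\text{almost surely},\qquad\PP(u_T\ne0)\ge\tfrac12 ,
$$
where $C$ is deterministic. If $\min(p,q)<2$, one can take $\dive b=0$ and $|u|\le1$.
\end{theorem}

Equal amounts of positive and negative mass will be created at the same points, and then sorted into larger and larger cubes. The total variation stays below $2$. Failure of \eqref{C} is an open condition in $r$, so we may assume $r>1$.

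\medskip
We need positive integers $\lambda,M,N$, with $\lambda$ a multiple of $40$, and $\eta>0$, such that $\sigma=\lambda^{-2-\eta}$ and $\nu=N\lambda^{-d}$ satisfy
\begin{equation}\label{P1}
\nu\le40^{-d},\qquad2M\sigma\le1,\qquad(M\sigma)^{1/q}\nu^{1/p}<\lambda\sigma,
\end{equation}
and also
\begin{equation}\label{P2}
M\nu=1,\qquad\text{or else}\qquad M\nu<1<M\nu^{1/r'}\ \text{ and }\ \nu\le\nu^{1/p}/\lambda .
\end{equation}
If $q<2$, take $M=1/\nu=40^d$, with $\eta$ small and $\lambda$ large. Otherwise take $\nu=\lambda^{-\alpha}$ and $M=\lambda^{2-\beta}$, with rational $\alpha\in[2,d]$ and $\beta\in[0,2)$ such that $\alpha/p+\beta/q>1$. Then \eqref{P1} holds for small $\eta$ and a suitable large $\lambda$. The exponents are chosen as follows.
\begin{itemize}
\item If $p<2$, take $(\alpha,\beta)=(2,0)$, so that $M\nu=1$.
\item If $p\ge2$ and $2r'\le d$, take $\beta=0$ and $p<\alpha<2r'$.
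\item If $p\ge2$ and $2r'>d$, take $\alpha=d$ and $\beta$ slightly below $2-d/r'$.
\end{itemize}
The last two choices are possible because \eqref{C} fails. They satisfy $\alpha/r'+\beta<2<\alpha+\beta$ and $\alpha(1-1/p)\ge1$, which is the second alternative in \eqref{P2}.

\subsection{The building block}

Let $I=[-\frac12,\frac12]^d$ and $\mathcal C=(-10,10)^d$, and put
$$
O^\pm=I\pm3e_1,\qquad O^0=I+6e_1,\qquad P=I\cup O^+\cup O^-\cup O^0 .
$$
Divide $I$ into cubes of side $40/\lambda$. Let $x_1,\dots,x_N$ be the centers of $N$ of them, and let $S_i(x)=x_i+x/\lambda$. The sets $S_i(\mathcal C)$ are disjoint subsets of $I$. Also cut $I$, by hyperplanes orthogonal to $e_1$, into $MN$ equal slabs $I_{l,i}$, $l\le M$, $i\le N$, and put $O^\pm_{l,i}=I_{l,i}\pm3e_1$.

A \emph{moving box} is a set $\xi(s)+D(s)I$, where the point $\xi$ and the positive diagonal matrix $D$ are continuous and piecewise smooth in $s$. The point $\xi+Dy$ has \emph{coordinate} $y$ and \emph{velocity} $\xi'+D'y$.

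\begin{lemma}\label{block}
There is $0\le\psi\in C_c^\infty(\mathcal C\setminus P)$ with the following property. For each $l\le M$ there are $2N$ moving boxes in $\mathcal C$, of nondecreasing volume, which go from $S_i(O^\pm)$ to $O^\pm_{l,i}$ as $s$ runs through $[0,1]$. There are also a bounded Borel field $w^l(s,x)$ supported in $\mathcal C$, and a bounded function $g^l(s)\ge0$, such that:

{\rm(a)} These boxes and the resting slabs $O^\pm_{l',i}$, $l'<l$, have disjoint interiors. In the interior of each of them, $w^l$ equals its velocity.

{\rm(b)} $\dive w^l\ge-g^l\psi$, and $g^l(s)=0$ unless all the boxes lie in $P$. If $M\nu=1$, then $g^l=0$ and $\dive w^l=0$.
\end{lemma}

\begin{proof}
We move the boxes one at a time, each in five stages.
\begin{enumerate}
\item Translate it to the center of $O^0$, keeping away from $O^\pm$ and from the waiting boxes. These obstacles stay disjoint when enlarged by $1/\lambda$ on each side. As $d\ge2$, the complement of the enlarged obstacles in $(-9,9)^d$ is connected, so the center can follow a polygonal path in it.
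\item Dilate it about its center, from volume $\lambda^{-d}$ to volume $1/(MN)$. This is an expansion if $M\nu<1$, and it is omitted if $M\nu=1$.
\item Deform it inside $O^0$, at constant volume, to the shape of a slab.
\item Translate it by $2e_2$, and then along $e_1$, to $O^\pm_{l,i}+2e_2$.
\item Slide it by $-2e_2$ into its place.
\end{enumerate}

In stages 1, 3 and 4 the velocity is affine and divergence free. It can be written as $\sum_j\partial_jA^{ij}$, with $A$ an antisymmetric matrix of polynomials depending linearly on the velocity. We use the field $\sum_j\partial_j(\chi A^{ij})$, where the cutoff $\chi$ equals $1$ near the box and vanishes on all other boxes.

In stage 2 we use $g^l(s)\chi(x)(x-6e_1)$. Here $g^l$ is the rate of dilation, and the cutoff $\chi\ge0$ equals $1$ near $O^0$ and vanishes near the rest of $P$. We take $\psi\ge|x-6e_1||\nabla\chi|$, and $g^l=0$ in all other stages.

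In stage 5 let $E$ be the range of $x_1$ on $O^\pm_{l,i}$, and put $A(x)=\chi(x)\int_0^{x_1}\one_E$. Now $\chi$ equals $1$ near the convex hull of $O^\pm\cup(O^\pm+2e_2)$, and vanishes near $I\cup O^\mp$. The field $(\partial_2A,-\partial_1A,0,\dots,0)$ is bounded and divergence free. It equals $-\one_E(x_1)e_2$ on that hull, so it vanishes in the interior of the other slabs. We use a suitable multiple of it.
\end{proof}

For a word $\mathbf i=(i_1,\dots,i_k)$ let $S_{\mathbf i}=S_{i_1}\circ\dots\circ S_{i_k}$. For a vector field $F$ and a scalar $\phi$ supported in $\mathcal C$, write
$$
F_{[k]}=\lambda^{-k}\sum_{|\mathbf i|=k}F\circ S_{\mathbf i}^{-1},\qquad
\phi_{[k]}=\sum_{|\mathbf i|=k}\phi\circ S_{\mathbf i}^{-1}.
$$
Then $\dive F_{[k]}=(\dive F)_{[k]}$ and $\|F_{[k]}\|_p=(\nu^{1/p}/\lambda)^k\|F\|_p$.

The volume displaced in stage 2 must be carried away. The open set
$$
\mathcal O=\mathcal C\setminus\Big(O^+\cup O^-\cup\bigcup_iS_i(P)\Big)
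$$
is connected, and $\psi_{[1]}-\nu\psi\in C_c^\infty(\mathcal O)$ has zero integral. Hence this function equals $\dive\Gamma$ for some vector field $\Gamma\in C_c^\infty(\mathcal O)$. By telescoping,
\begin{equation}\label{drain}
\Gamma^k:=\sum_{j=0}^{k-1}\nu^{k-1-j}\,\Gamma_{[j]}\qquad\text{satisfies}\qquad
\dive\Gamma^k=\psi_{[k]}-\nu^k\psi .
\end{equation}

\subsection{The cascade}

\begin{proof}[Proof of Theorem \ref{nonuni}]
1. \emph{The drift.} Let $T_0\le T$ be small, and call $[0,T_0)$ the window of generation $0$. A window of generation $k$ has length $T_0\sigma^k$, and we divide it into $M$ equal rounds. Each round consists of a window of generation $k+1$, followed by a \emph{work interval} of generation $k$. The latter has length at least $T_0\sigma^k/(2M)$. The work intervals are disjoint, and they cover $[0,T_0)$ up to a null set.

On a work interval $J$ of generation $k$ which belongs to the $l$-th round, put
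$$
b(t,\cdot)=\frac1{|J|}\Big(w^l(s,\cdot)_{[k]}+g^l(s)\,\Gamma^k\Big),\qquad s=\frac{t-\inf J}{|J|}.
$$
Put $b=0$ at all other times. By \eqref{P2}, $\|b(t)\|_p\le C(k+1)(\nu^{1/p}/(\lambda\sigma))^k$ on $J$. The work intervals of generation $k$ have total length at most $T_0(M\sigma)^k$, so $b\in L^qL^p$ by \eqref{P1}.

If $M\nu=1$, then $\dive b=0$ and we take $g=0$. Otherwise \eqref{drain} gives $\dive b\ge-C\nu^k/|J|$ on $J$. There are $M^{k+1}$ such intervals and $M\nu<1$, so $\dive b\ge-g$ with $g\in L^1(0,T)$.

\medskip
2. \emph{Parcels.} To each work interval $J$ of generation $k$ we attach the images, under the maps $S_{\mathbf i}$ with $|\mathbf i|=k$, of the $2N$ moving boxes of Lemma \ref{block}. We call them parcels of generation $k$. They are born at the start of $J$, move during $J$, and then rest until the end of their window, when they cease to exist. Thus a parcel of generation $k$ is born as the union of the final positions of $MN$ parcels of generation $k+1$.

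At each time the existing parcels have disjoint interiors, and $b$ equals the velocity of each parcel in its interior. Indeed, during $J$ the parcels of generation $j<k$ rest in the sets $S_{\mathbf i}(O^\pm)$, $|\mathbf i|=j$. These do not meet any $S_{\mathbf i'}(\mathcal C)$ with $|\mathbf i'|>j$. Moreover, when $g^l\ne0$, every $\Gamma_{[j]}$ with $j<k$ vanishes on all parcels, by Lemma \ref{block}(b) and the definition of $\mathcal O$.

Let $\varrho_t$ be the density which spreads the mass $(MN)^{-k-1}$ uniformly over each existing parcel of generation $k$, and let $\varrho_{T_0}=\one_{O^+\cup O^-}$. On the parcels of generation $k$ we have $\varrho_t\le(M\nu)^{-k-1}$, and their total volume at any time is at most $C\nu^k$. Altogether there are $2(MN)^{k+1}$ such parcels, and their points travel a distance at most $C\lambda^{-k}$. Using \eqref{P2}, we obtain
\begin{equation}\label{rho}
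\sup_t\|\varrho_t\|_r<\infty,\qquad\int_0^{T_0}\!\!\int|b|\,\varrho_t\,dx\,dt<\infty .
\end{equation}
Furthermore, $\varrho_t$ is bounded when $t$ lies in a work interval, and $\varrho\le1$ if $M\nu=1$.

\medskip
3. \emph{Labels.} Let $F:I\to I$ stretch each slab $I_{l,i}$ along $e_1$ onto $I$. This map preserves Lebesgue measure. For $z\in I$ put $z_k=F^k(z)$. Let $\vartheta=\lambda^{-\eta/4}$, and fix $\ve>0$ so small that
$$
\mathcal G=\{z\in I:\ {\rm dist}(z_k,\partial I)>\ve\vartheta^k\ \text{ for all }k\ge0\}
$$
has measure at least $\frac12$.

Each $z\in\mathcal G$ and each sign determine a chain of parcels $\Pi_k^\pm$. Namely, $\Pi_0^\pm$ ends as the slab of $O^\pm$ corresponding to the slab of $I$ which contains $z_0$. Similarly, $\Pi_k^\pm$ ends as the slab of the newborn $\Pi_{k-1}^\pm$ corresponding to $z_k$. The lifetime $[t_{k+1}(z),t_k(z)]$ of $\Pi_k^\pm$ does not depend on the sign. At time $t_k$, the change of coordinates from $\Pi_k^\pm$ to $\Pi_{k-1}^\pm$ is $1$-Lipschitz and sends $z_{k+1}$ to $z_k$.

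\medskip
4. \emph{The noise.} Let $\ve'>0$. In each window of generation $k$, starting at $s$ say, consider the first time at which a component of $B_t-B_s$ reaches $\pm\ve'(\vartheta/\lambda)^k$. Let $\tau$ be the infimum of $T_0$ and of those hitting times which occur within their windows. The probabilities of these occurrences add up to at most
$$
2d\sum_{k\ge0}M^k\exp\Big(-\frac{\ve'^2\lambda^{k\eta/2}}{2T_0}\Big).
$$
For small $T_0$ this is below $\frac12$, so $\PP(\tau=T_0)\ge\frac12$. By the Borel-Cantelli lemma the infimum is almost surely attained. Each hitting time has an absolutely continuous law. Hence, almost surely, $\tau$ equals $T_0$ or lies in a work interval, and so $\|\varrho_\tau\|_\infty<\infty$.

\medskip
5. \emph{Trajectories.} For $n\ge1$ let $b^n$ be the convolution of $b$ in $x$ with a symmetric mollifier of radius $\delta_n\to0$. Let $X_z^\pm$ solve $dX=b^n(t,X)\,dt+dB$, starting at time $t_n(z)$ from the point of $\Pi^\pm_{n-1}$ with coordinate $z_n$. The two starting points are at distance $6\lambda^{-n}$.

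A parcel of generation $k$ has the form $\xi(t)+\lambda^{-k}D(t)I$. The bounds of $D$ and $D^{-1}$, and the total variation of $D^{-1}$, are independent of the parcel and of $T_0$. At distance greater than $\delta_n$ from its boundary we have $b^n=b$ in the parcel, since $b$ is affine there. While $X_z^\pm$ stays in that region, its coordinate satisfies
\begin{equation}\label{dy}
dy=\lambda^kD(t)^{-1}\,dB_t .
\end{equation}
Integrating by parts, we see that up to time $\tau$ the coordinate moves by at most $C\ve'\vartheta^k$ during the lifetime of the parcel. We add these errors from generation $n-1$ down to generation $k$, using step 3. For $t\in[t_{k+1},t_k]$ with $t\le\tau$, we obtain
$$
|y(t)-z_{k+1}|\le\frac{C\ve'\vartheta^k}{1-\vartheta}\le\frac\ve2\,\vartheta^{k+1},
$$
provided $\ve'$ is small. This choice does not depend on $n$ or $T_0$. By the definition of $\mathcal G$, the estimate keeps $X_z^\pm$ at distance at least $c\,(\vartheta/\lambda)^n$ from the boundary of its parcel. We take $\delta_n$ smaller than this. By continuity, $X^\pm_z$ then follows its chain of parcels until time $\tau$.

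\medskip
6. \emph{Approximate solutions.} Define the adapted process
$$
u_t^n=\int_{\mathcal G}\one_{\{t_n(z)\le t\wedge\tau\}}\big(\delta_{X_z^+(t)}-\delta_{X_z^-(t)}\big)\,dz .
$$
We claim that $|u_t^n|\le\varrho_t$ for $t\le\tau$. This holds for the mass injected into a newborn parcel of generation $n-1$. It persists during the life of a parcel, because by \eqref{dy} all coordinates in it undergo the same translation. It also persists when $MN$ parcels merge, because $\varrho$ does not change there.

After $\tau$, the measure $u^n$ is transported by the flow of $b^n$, whose Jacobian is at least $e^{-\|g\|_{L^1}}$. Thus $\|u^n_t\|_r\le C$ by \eqref{rho}, and
$$
|u_t^n|\le U_t:=\varrho_t\one_{\{t\le\tau\}}+e^{\|g\|_{L^1}}\|\varrho_\tau\|_\infty\one_{\{t>\tau\}},
\qquad\iint|b|\,U<\infty\quad\text{a.s.}
$$
Differentiate $\vp(X_z^\pm-B)$ in time and integrate in $z$. Recall that $b^n=b$ along the trajectories before $\tau$. We find that $u^n$ satisfies \eqref{path}, with drift $b$ and $u_0=0$, up to an error at most
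\begin{equation}\label{small}
\|\nabla\vp\|_\infty\big(6\lambda^{-n}+C\|\varrho_\tau\|_\infty\|b^n-b\|_{L^1(U_T)}\big).
\end{equation}
This tends to zero almost surely.

\medskip
7. \emph{The limit.} The functions $u^n/U$, with $0/0=0$, are bounded by $1$. By Mazur's lemma, there are deterministic convex combinations $\hat u^j$ of $(u^n)_{n\ge j}$ which converge almost everywhere on $\Omega\times U_T$ to some $u$. By dominated convergence, $b\hat u^j\to bu$ in $L^1(U_T)$ almost surely. Then \eqref{small} shows that $\la\hat u_t^j,\vp(\cdot-B_t)\ra$ converges uniformly in $t$.

Since $r>1$, it follows that $\hat u_t^j$ converges weakly-star in $L^r$ for every $t$. We redefine $u_t$ as this limit, which changes it only on a null set of times. The process $u$ is adapted, admissible, bounded in $L^r$, and satisfies \eqref{path} with $u_0=0$. By Lemma \ref{shift} it is a weak solution.

On $\{\tau=T_0\}$ we have $\int_{O^+}u^n_{T_0}\,dx=|\mathcal G|\ge\frac12$ for all $n$, so $u_{T_0}\ne0$. After $T_0$ the drift vanishes, and $u_T$ is a translate of $u_{T_0}$. Finally, if $\min(p,q)<2$, then $M\nu=1$, $g=0$ and $U\le1$.
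\end{proof}

\section{Final comments}

1. Theorem \ref{uni}(ii) yields weak stability with respect to the drift, a question raised in \cite[Section 3]{NO}. Fix $\omega\in\Omega_0$ and let $b^k\to b$ in $L^1(0,T;L^{r'}_{\rm loc})$. Let $u^k$ solve \eqref{path} with drift $b^k$. Assume that $u^k$ is bounded in $L^\infty L^r$ and that $u_0^k$ converges weakly-star to $u_0$. The functions $\la u_t^k,\vp(\cdot-B_t)\ra$ are equicontinuous, and every limit point solves \eqref{path}. Hence $u_t^k$ converges weakly-star to the unique solution, for every $t$. If $\dive b\ge-g(t)$ with $g\in L^1(0,T)$, the solutions for mollified drifts have the required bound. So the problem is then well posed for every $u_0\in L^r$.

\bigskip
2. As in \cite{NO}, we have taken $p,q<\infty$. For $q=\infty$, the setting of \cite{MS}, Theorem \ref{uni} gives uniqueness when $p\ge2r'$ or $p>d$. If $p<\min(d,2r')$, we may take $\beta=0$ and $\alpha>p$ in Section 3. Then $\nu^{1/p}<\lambda\sigma$ for small $\eta$, and the counterexample lies in $L^\infty L^p$. For finite $p$, only the case $q=\infty$, $p=d<2r'$ is not decided here.

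\bigskip
3. Condition \eqref{C} is sharp for general drifts, and for drifts with $\dive b\ge-g(t)$, $g\in L^1$. For bounded solutions, Theorem \ref{nonuni} shows that it is also sharp among divergence-free drifts. For $r<\infty$ and $p,q\ge2$, however, our examples expand volume, and we do not claim that \eqref{C} is necessary when $\dive b=0$. In the deterministic Sobolev theory with incompressible fields, uniqueness extends beyond the DiPerna-Lions range, see \cite{BCDL,BCK} and, for signed solutions, \cite{CS,Hu}. We leave open the corresponding question for signed solutions of \eqref{SCE}.

\end{document}
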